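\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,amscd,enumerate,bbm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{corr}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thm*}{Theorem}

\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\Gmp}[1]{{\mathbb{G}_m^{\wedge #1}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tunit}{\mathbbm{1}}
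\newcommand{\git}{/\!\!/}

\title[Real Realisation and Burnside Rings]{Real Realisation and Burnside Rings in
Equivariant Motivic Homotopy Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over $\QQ$ or $\RR$, and let $\Gamma$ be a maximal
compact subgroup of $G(\CC) \rtimes \mathrm{Gal}(\CC/\RR)$. We describe the
$\rho$-localisation of the category of genuine motivic $G$-spectra, over any
Noetherian base $S$ of finite dimension. It is the category of sheaves on the real
spectrum of $S$ with values in genuine $\Gamma$-spectra on which the Euler class of
the sign representation is invertible.

We then turn to the endomorphism ring of the equivariant motivic sphere itself. Over
$\RR$, we show that its quotient by the nilradical is tom Dieck's Burnside ring of
$\Gamma$. For a split torus over a field of characteristic zero we compute the whole
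group: it is a sum of Milnor--Witt $K$-groups, one for each subgroup of the character
lattice.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two basic computations tie the motivic stable homotopy category $\SH(S)$ to quadratic
forms and to real algebraic geometry. The first is due to Morel \cite{Mor04}: over a
field $k$, the endomorphism ring of the sphere $\tunit$ is the Grothendieck--Witt ring
$GW(k)$. The second is due to Bachmann \cite{Bac18}. If $\rho\colon \tunit \to \Gm$ is
the map defined by the unit $-1$, then $\SH(S)[\rho^{-1}]$ is the category $\Sp(RS)$ of
sheaves of spectra on the real spectrum $RS$.

For a reductive group $G$ in characteristic zero, Hoyois \cite{Hoy17} has constructed a
category $\SH^G(S)$ of genuine motivic $G$-spectra. What becomes of the two computations
in this setting? For finite constant groups, the endomorphisms of the sphere are
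described by the splitting theorem of Gepner--Heller \cite{GH23}. As far as we know,
neither question had been answered for any group of positive dimension. Such a group has
infinitely many conjugacy classes of subgroups. Moreover its affine homogeneous spaces
are usually not proper, and so the Wirthm\"uller and Adams morphisms, on which the
theory for finite groups rests, need not be equivalences \cite[Section 1.4.1]{Hoy17}.

It is not even clear at first which topological category to expect. The real points
$X(\RR)$ with their action of $G(\RR)$ carry too little information: they do not
distinguish the actions of $\Gm$ on itself with weights $1$ and $3$. One has to use the
complex points, on which the Lie group
\[ \mathcal{G} = G(\CC) \rtimes \mathrm{Gal}(\CC/\RR) \]
acts. Choose a maximal compact subgroup $\Gamma \subset \mathcal{G}$ and put
$K = \Gamma \cap G(\CC)$. Let $\sigma$ be the sign representation of
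$\Gamma/K = \ZZ/2$, and let $a\colon S^0 \to S^\sigma$ be its Euler class in the category
$\Sp^\Gamma$ of genuine $\Gamma$-spectra. Our main result is the following.

\begin{thm*}[see Theorem \ref{thm:main}]
Let $k \subset \RR$ be a subfield with only one ordering, for example $\QQ$ or $\RR$.
Let $G$ be a reductive group over $k$, not necessarily connected, and $S$ a Noetherian
$k$-scheme of finite dimension. There is a symmetric monoidal equivalence
\[ \SH^G(S)[\rho^{-1}] \simeq \Sp(RS) \otimes \Sp^\Gamma[a^{-1}]. \]
For $S = \Spec(\RR)$ it is induced by $X \mapsto X(\CC)$.
\end{thm*}

This determines all $\rho$-local equivariant motivic stable stems in terms of classical
stable homotopy groups (Corollary \ref{corr:stems}). For $G = \Gm$ we have
$\Gamma = O(2)$, and over $\RR$ the $i$-th stem is
$\pi_i^s \oplus \bigoplus_{n \ge 1} \pi_i^s(B\ZZ/2_+)$.

The same methods give information before inverting $\rho$. We call
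$[\tunit, \tunit]_{\SH^G(k)}$ the \emph{motivic Burnside ring} of $G$, and write
$A(\Gamma) = [\tunit, \tunit]_{\Sp^\Gamma}$ for the Burnside ring of a compact Lie
group.

\begin{thm*}[see Theorem \ref{thm:burnside}]
For a reductive group $G$ over $\RR$, realisation induces an isomorphism
\[ [\tunit, \tunit]_{\SH^G(\RR)}/\text{nilpotents} \cong A(\Gamma). \]
For a reductive group over $\CC$ the same holds with $A(K)$ in place of $A(\Gamma)$.
\end{thm*}

For trivial $G$ this is the isomorphism $GW(\RR) \cong A(\ZZ/2)$. In general the
nilradical can be very large, as our last result shows.

\begin{thm*}[see Theorem \ref{thm:torus}]
Let $T$ be a split torus over a field $k$ of characteristic zero, with character lattice
$M$. Then
\[ [\tunit, \tunit]_{\SH^T(k)} \cong \bigoplus_{L \subset M} K^{MW}_{\rk L}(k), \]
where $L$ runs through all subgroups of $M$.
\end{thm*}

The closest earlier work is that of Bachmann and Gepner--Heller quoted above. We use
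Bachmann's theorem as an input. We believe that the $\rho$-local category for the
constant group of order two has also been described by Bachmann, and claim no novelty in
that case. For trivial $G$, the realisation to $\ZZ/2$-spectra is constructed by
Heller--Ormsby \cite{HO16}, and its relation to $\rho$-localisation is studied by
Elmanto--Shah \cite{ES21}. An unstable form of Bachmann's theorem is proved in
\cite{ABEH25}. Mantovani--Matszangosz--Wendt \cite{MMW26} study the real realisation of
Borel constructions for algebraic groups, rather than of genuine $G$-spectra.

\paragraph{Overview of the proof.}
We argue by isotropy separation, as in classical equivariant homotopy theory
\cite{LMS86}. The role of the spaces $\Gamma/H$ is played by \emph{orbits}, by which we
mean affine homogeneous spaces, possibly without rational points. Every orbit $O$ has a
geometric fixed point functor $\Phi^O$, with values in non-equivariant motivic spectra.

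The difficulty is that a $G$-variety contains orbits over many different fields, so that
the orbits over $k$ do not see all of $\SH^G(k)$. After inverting $\rho$, Bachmann's
theorem lets us discard all fields except the real closed ones. Over these, orbits are
rigid: each is already defined over a finite extension of $k$. We deduce that orbits
over finite extensions of $k$ generate $\SH^G(S)[\rho^{-1}]$ as a module over $\Sp(RS)$.

It remains to compare maps out of an orbit $O$ in the motivic and topological
categories. We split the target into a part built from orbits with smaller stabilisers
and a part which vanishes on these. On the second part, maps out of $O$ are computed by
$\Phi^O$, and we are in the non-equivariant situation. For the first part one would
classically use the Wirthm\"uller isomorphism. We use instead that orbits are dualisable,
which allows us to exchange source and target and conclude by induction.

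\paragraph{Overview of the article.}
In Sections \ref{sec:motivic} and \ref{sec:orbits} we collect what we need about
equivariant motivic spectra and about homogeneous spaces. In Section \ref{sec:fixed} we
extend the geometric fixed point functors of Gepner--Heller to arbitrary orbits. Section
\ref{sec:prelim} proves the generation statement, and Section \ref{sec:main} the
comparison theorems. The last two sections treat Burnside rings.

\paragraph{Notation.}
Throughout, $k$ is a field of characteristic zero and $G$ is a reductive group over $k$,
possibly disconnected. We use $\infty$-categories. We write $\map$ for mapping spectra,
$DE$ for the dual of $E$, and $Y_+$ for the suspension spectrum of a smooth scheme $Y$.
An \emph{ideal} is a localising tensor ideal. A \emph{ring} is a unital algebra in the
homotopy category, so a ring vanishes if and only if its unit map does. A dualisable
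object $E$ is a retract of $E \otimes DE \otimes E$. Hence $E$ and $DE$ generate the same
ideal.

\section{Recollections on Equivariant Motivic Homotopy Theory}
\label{sec:motivic}

A \emph{base} is a Noetherian $k$-scheme of finite dimension with trivial action. Bases
are affine unless stated otherwise. A \emph{$G$-scheme} is a $G$-quasi-projective scheme
over some base. For a $G$-scheme $X$ we write $\Sm^G_X$ for the category of smooth
$G$-schemes over $X$. An \emph{affine bundle} is an equivariant torsor under an
equivariant vector bundle, and $\Th(V) = V/(V \setminus 0)$ is the Thom space. We need
the following properties of the categories $\SH^G(X)$.

\begin{enumerate}[({E}1)]
\item Let $X$ be affine and $\mathcal{C}$ a stable, presentably symmetric monoidal
  category. Cocontinuous symmetric monoidal functors $\SH^G(X) \to \mathcal{C}$ are the
  same as symmetric monoidal functors $\Sm^G_X \to \mathcal{C}$ which take $\emptyset$ to
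  $0$, Nisnevich squares to pushouts, affine bundles to equivalences, and Thom spaces of
  representations to invertible objects. This is the definition of $\SH^G(X)$
  \cite[Sections 1.3 and 6.1]{Hoy17}. (Every equivariant vector bundle on $X$ is a summand
  of one coming from a representation.)
\item The objects $\Th(V)^{-1} \otimes Y_+$, with $V$ a representation and
  $Y \in \Sm^G_X$ affine, are compact generators \cite[Section 6.1]{Hoy17}.
\item For $f$ smooth, $f^*$ has a left adjoint $f_\#$ satisfying base change and the
  projection formula. The restrictions to an invariant closed subscheme and to its
  complement are jointly conservative \cite[Theorem 1.1]{Hoy17}.
\item For a closed immersion $Z \subset Y$ in $\Sm^G_X$, deformation to the normal bundle
  $N$ gives $Y/(Y \setminus Z) \simeq \Th(N)$. For $f$ smooth and projective, with
  relative tangent bundle $T_f$, we have $f_\# \simeq f_*(\Th(T_f) \otimes -)$, and hence
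  $f_\#$ preserves dualisable objects \cite[Theorems 1.3 and 1.5]{Hoy17}.
\item Every $G$-scheme carries an affine bundle with affine total space
  \cite[Section 2]{Hoy17}.
\item Let $Q = \lim Q_\alpha$ be a base which is a cofiltered limit of bases, and $X$ an
  affine $G$-scheme over $Q_0$. For $E \in \SH^G(X)$ we have
  $[\tunit, E|_{X_Q}] = \colim_\alpha [\tunit, E|_{X_{Q_\alpha}}]$.
\end{enumerate}

The last property follows from the first two. Indeed smooth $G$-schemes, Nisnevich squares
and affine bundles over $X_Q$ are finitely presented, so they descend to a finite stage.
By (E1), $\SH^G(X_Q)$ is thus the colimit of the $\SH^G(X_{Q_\alpha})$ in presentable
categories. By (E2) the transition functors preserve compact objects.

We put
\[ \D^G(X) = \SH^G(X)[\rho^{-1}], \qquad \D(S) = \SH(S)[\rho^{-1}]. \]
These are smashing localisations, so they are compatible with $f^*$ and $f_\#$, and
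compact generators remain compact generators. For a base $S$, the trivial action defines
a functor $\SH(S) \to \SH^G(S)$, which we omit from the notation. It preserves compact
objects, so its right adjoint $E \mapsto E^G$ is cocontinuous. The same applies to
$\D(S) \to \D^G(S)$.

A family of \'etale maps $U_i \to S$ is a \emph{real \'etale cover} if the $RU_i$ cover
$RS$. We write $\Sp(RS)$ for the category of hypercomplete sheaves of spectra on $RS$.

\begin{thm}[{Bachmann \cite[Theorem 35 and Proposition 36]{Bac18}}] \label{thm:bachmann}
Let $S$ be a Noetherian scheme of finite dimension.
\begin{enumerate}[(1)]
\item The category $\D(S)$ is the real \'etale localisation of $\SH(S)$, and the canonical
  functor $\Sp(RS) \to \D(S)$ is an equivalence. In particular, for a real \'etale cover
  $\{U_i \to S\}$ the objects $U_{i+}$ generate the unit ideal of $\D(S)$.
\item The functor $r_\RR\colon \D(\RR) \to \Sp$ induced by $Y \mapsto Y(\RR)$ is an
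  equivalence.
\end{enumerate}
\end{thm}

\section{Recollections on Orbits}
\label{sec:orbits}

Let $F/k$ be a field extension. An \emph{orbit over $F$} is an affine $G$-scheme $O$ over
$F$ such that $O_{\bar F} \cong G_{\bar F}/H$ for a closed subgroup $H$. By Matsushima's
criterion, $G_{\bar F}/H$ is affine if and only if $H$ is reductive. The \emph{size} of $O$
is the pair
\[ |O| = (\dim H, \#\pi_0 H). \]
We order sizes lexicographically. This is a well-ordering, and passing to a proper
subgroup lowers the size. We call $O$ an \emph{algebraic orbit} if $F/k$ is finite. In
this case $O \in \Sm^G_k$. Note that $\Spec(k)$ is an algebraic orbit.

The next two lemmas are consequences of Luna's work on \'etale slices.

\begin{lemm} \label{lemm:retraction}
Let $Y$ be an affine $G$-scheme over $F$ with $\mathcal{O}(Y)^G = F$. Then $Y$ contains a
unique closed orbit $Z$ over $F$, and there is an equivariant $F$-morphism $Y \to Z$.
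\end{lemm}
\begin{proof}
Over $\bar F$ there is a unique closed orbit, and it descends to $F$ by uniqueness. Embed
$Y$ as a closed subscheme of a representation $V$. Then $Y$ lies in the scheme-theoretic
fibre $V_v$ of $V \to V \git G$ over an $F$-point $v$. Choose an invariant complement
$N \subset Z \times V$ to the tangent bundle of $Z$. The addition map $N \to V$ is \'etale
along the zero section, which is a closed orbit mapping isomorphically to $Z$. By Luna's
fundamental lemma \cite[Section II.2]{Lun73}, over a neighbourhood of the image $t$ of $Z$
in $N \git G$, the map $N \to V$ is the base change of $N \git G \to V \git G$. Hence
$N_t \to V_v$ is an isomorphism. (This may be checked over $\bar F$.) Now take the
composite $Y \subset V_v \cong N_t \to Z$.
\end{proof}

\begin{lemm} \label{lemm:rigid}
Let $F'/k$ be an extension which is algebraically closed or real closed. Then every orbit
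over $F'$ is the base change of an algebraic orbit.
\end{lemm}
\begin{proof}
Let $F$ be the algebraic closure of $k$ in $F'$. It is enough to descend a given orbit $Z$
to $F$.

Suppose that $F'$ is algebraically closed. We can embed $Z$ as a closed orbit in $V_{F'}$,
for a representation $V$ over $F$. The quotient $V \git G$ has a finite stratification such
that, over each stratum, the closed orbits form an \'etale locally trivial fibration with
fibre of the form $G_F/H$ \cite[Section III.2]{Lun73}. Thus $Z \cong (G_F/H)_{F'}$ for one
of these groups $H$.

Suppose now that $F'$ is real closed, so that $F$ is too. By the first case,
$Z_{F'(i)} \cong (G/H)_{F'(i)}$ with $H$ defined over $F(i)$. The descent datum of $Z$ has
the form $xH \mapsto \bar x g H$, where $g \in G(F'(i))$ satisfies
\[ \bar H = g H g^{-1}, \qquad \bar g g \in H. \]
Two such elements $g, g'$ define isomorphic orbits if and only if
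$g'H = \bar n^{-1} g n H$ for some $n$ normalising $H$. All these conditions are
semi-algebraic over $F$. The set of classes of solutions over $F$ is either empty, or in
bijection with $H^1(F, W)$, where $W$ is the automorphism group of one $F$-form. The
latter set is finite by the theorem of Borel--Serre \cite[Section III.4.3]{Ser97}. Choose
representatives $g_1, \dots, g_m$. The statement that every solution is equivalent to one
of the $g_j$ is of first order, so by the Tarski--Seidenberg principle it holds over $F'$.
\end{proof}

Now let $k = \RR$, and let $K \subset \Gamma \subset \mathcal{G}$ be as in the introduction.
In a Lie group with finitely many components, a maximal compact subgroup meets every
component and contains a conjugate of every compact subgroup \cite[Chapter XV]{Hoc65}. The
group $K$ is maximal compact in $G(\CC)$, and $G(\CC)$ is its complexification. For a closed
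subgroup $H \subset \Gamma$, let $(H \cap K)_\CC \subset G(\CC)$ be the Zariski closure of
$H \cap K$, and put $\mathcal{H} = (H \cap K)_\CC \cdot H$. Then $\mathcal{G}/\mathcal{H}$ is
a union of one or two affine homogeneous spaces of $G(\CC)$, and complex conjugation acts on
it by an antiregular involution. So there is a real affine $G$-variety $O_H$ with
\[ O_H(\CC) = \mathcal{G}/\mathcal{H}. \]
It is an orbit over $\RR$ if $H \not\subset K$, and an orbit over $\CC$ if $H \subset K$. Its
size is $(\dim H, \#\pi_0(H \cap K))$.

\begin{lemm} \label{lemm:compact}
Every algebraic orbit is isomorphic to some $O_H$. The map $\Gamma/H \to O_H(\CC)$ is a
$\Gamma$-homotopy equivalence.
\end{lemm}
\begin{proof}
If $O$ is an algebraic orbit, then $\mathcal{G}$ acts transitively on $O(\CC)$. Let $H$ be a
maximal compact subgroup of the stabiliser of a point $x$. After moving $x$ we may assume
that $H \subset \Gamma$. The group $G(\CC)_x$ is reductive, so it equals $(H \cap K)_\CC$.
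Thus $O \cong O_H$.

Let $\mathfrak{m}$ be an $H$-invariant complement of $\mathrm{Lie}(H)$ in $\mathrm{Lie}(K)$,
orthogonal for a $\Gamma$-invariant inner product. By the Mostow decomposition
\cite{Mos55}, the map
\[ \Gamma \times^H i\mathfrak{m} \to \mathcal{G}/\mathcal{H}, \qquad
   (\gamma, \xi) \mapsto \gamma \exp(\xi) \mathcal{H} \]
is a diffeomorphism. The left hand side is an equivariant vector bundle over $\Gamma/H$.
\end{proof}

\section{Geometric Fixed Points}
\label{sec:fixed}

For finite constant groups, the constructions of this section are due to Gepner--Heller
\cite{GH23}.

Let $O$ be an orbit over $F$, let $S$ be a base over $F$, and write
$\pi\colon O_S = O \times_F S \to S$. The stabilisers of the points of $O$ form a reductive
group scheme over $O$, which acts on every $Y \in \Sm^G_{O_S}$. Let $Y^{fix} \subset Y$ be its
scheme of fixed points. Then
\[ Y^{fix} \cong O \times_F \Phi(Y), \]
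where $\Phi(Y)$ is the scheme of equivariant sections of $Y \to O_S$, and $\Phi(Y)$ is smooth
over $S$. Indeed, after a finite Galois extension we have $O = G/H$ and $Y = G \times^H Y_0$,
and then $\Phi(Y) = Y_0^H$.

This description, together with linear reductivity of $H$, also shows that $\Phi$ preserves
finite products, Nisnevich squares, vector bundles and affine bundles. By (E1) it extends to a
cocontinuous symmetric monoidal functor
\[ \Phi\colon \SH^G(O_S) \to \SH(S). \]
It commutes with base change in $S$ and satisfies $\Phi \pi^* \simeq \mathrm{id}$ on $\SH(S)$.

Call an equivariant vector bundle $V$ on $O$ \emph{moving} if $V^{fix}$ is the zero section.
Let $\mathcal{P} \subset \SH^G(O_S)$ be the ideal generated by the objects
$(V_S \setminus 0)_+$ with $V$ moving. We call $E \in \SH^G(O_S)$ \emph{concentrated} if
$E \otimes \mathcal{P} = 0$. Concentrated objects form an ideal, and are preserved by base
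change in $S$.

\begin{prop} \label{prop:phi}
The functor $\Phi$ induces an equivalence $\SH^G(O_S)/\mathcal{P} \simeq \SH(S)$. Consequently:
\begin{enumerate}[(1)]
\item $\SH^G(O_S)$ is generated, as a localising subcategory, by $\mathcal{P}$ and
  $\pi^*\SH(S)$.
\item If $E$ is concentrated, then $\map(E', E) \to \map(\Phi E', \Phi E)$ is an equivalence for
  all $E'$. In particular $\Phi E = 0$ implies $E = 0$.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that $Y_+ \in \mathcal{P}$ whenever $Y^{fix} = \emptyset$. By (E5) we may assume
that $Y$ is affine. It then embeds into $O_S \times V_0$, for a representation $V_0$ over $F$.
The bundle $O \times V_0$ is the sum of its fixed part and a moving bundle $V$. Since $Y$ has no
fixed points, the projection maps it to $V_S \setminus 0$. The graph of this map exhibits $Y_+$
as a retract of $Y_+ \otimes (V_S \setminus 0)_+$.

Now let $Y \in \Sm^G_{O_S}$ be arbitrary, and let $N$ be the normal bundle of $Y^{fix}$. Neither
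$Y \setminus Y^{fix}$ nor $N \setminus 0$ has fixed points. Hence in
\[ Y^{fix}_+ \to Y_+ \to Y/(Y \setminus Y^{fix}) \simeq \Th(N) \]
the second map and the composite are equivalences modulo $\mathcal{P}$. So is then the first map.

Write $\ell$ for the quotient functor. The inclusions $Y^{fix} \to Y$ form a symmetric monoidal
natural transformation, so by (E1) we obtain $\ell \pi^* \Phi \simeq \ell$. On the other hand
$\Phi$ annihilates $\mathcal{P}$, so $\Phi = \bar\Phi \ell$, and
$\bar\Phi \ell \pi^* \simeq \mathrm{id}$. Thus $\bar\Phi$ and $\ell\pi^*$ are inverse
equivalences. This also gives (1).

For (2), note that $(V_S \setminus 0)_+$ is dualisable, being the fibre of
$\tunit \to \Th(V_S)$. Hence a concentrated object is right orthogonal to $\mathcal{P}$.
\end{proof}

If $E$ is a $G$-spectrum over a base to which $S$ maps, we put $\Phi^O E = \Phi(E|_{O_S})$. For a
smooth $G$-scheme $Y$, the spectrum $\Phi^O(Y_+)$ is thus the suspension spectrum of the scheme of
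equivariant maps $O \to Y$.

\section{Preliminary Observations}
\label{sec:prelim}

The following is the equivariant form of an argument of Riou \cite{Rio05}.

\begin{lemm} \label{lemm:dualisable}
For $Y \in \Sm^G_k$ affine, $Y_+$ is dualisable. Hence $\SH^G(k)$ and $\D^G(k)$ are generated by
compact dualisable objects.
\end{lemm}
\begin{proof}
Take the closure of $Y$ in the projective completion of a representation. Apply functorial
resolution of singularities, and then functorial principalisation to the ideal of the boundary
\cite[Chapter 3]{Kol07}. Both are equivariant. We obtain
$Y = P \setminus (D_1 \cup \dots \cup D_m)$, where $P$ is a smooth projective $G$-scheme and the
$D_j$ are smooth invariant divisors with normal crossings.

For any such $P, D_1, \dots, D_m$ and any equivariant vector bundle $N$ on $P$, we show by
induction on $m$ that $\Th(N|_Y)$ is dualisable. The case $m = 0$ is (E4). Otherwise put
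$Y' = P \setminus (D_1 \cup \dots \cup D_{m-1})$. Purity gives a cofibre sequence
\[ \Th(N|_Y) \to \Th(N|_{Y'}) \to \Th\bigl((N \oplus N_{D_m/P})|_{D_m \cap Y'}\bigr), \]
and the last two terms are dualisable by induction. The final claim follows from (E2).
\end{proof}

Let $Y$ be an affine $G$-scheme over a field $F/k$. Invariants commute with base change, so Lemma
\ref{lemm:retraction} applies to the fibre $Y_q$ over any point $q \in Y \git G$. We write $Z_q$
for the closed orbit of $Y_q$. It is an orbit over the residue field $\kappa(q)$.

\begin{lemm} \label{lemm:detection}
Let $R \in \SH^G(k)$ be a ring, and $Y$ as above. Each of the following conditions implies that
$R|_Y = 0$.
\begin{enumerate}[(1)]
\item $R$ vanishes on $Z_q$ for all $q \in Y \git G$.
\item $R$ is $\rho$-local, and vanishes on $(Z_q)_r$ for all $q$ and all real closures $r$ of
  $\kappa(q)$.
\end{enumerate}
\end{lemm}
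\begin{proof}
(1) We show by Noetherian induction that $R$ vanishes over every closed subscheme
$Q \subset Y \git G$. By (E3) we may assume that $Q$ is integral, with generic point $q$. There is
an equivariant map $Y_q \to Z_q$, so $R$ vanishes on $Y_q$. By (E6) the unit of $R$ is null over a
dense open subset of $Q$, so $R$ vanishes there. Over the complement it vanishes by induction. We
conclude by (E3).

(2) We verify (1). By (E6), every real closure of $\kappa(q)$ contains a finite extension
$\kappa'$ of $\kappa(q)$ such that $R$ vanishes on $(Z_q)_{\kappa'}$. The schemes $\Spec(\kappa')$
form a real \'etale cover of $\Spec(\kappa(q))$, which is empty if $\kappa(q)$ has no ordering. The
objects $A \in \D(\kappa(q))$ with $A \otimes R|_{Z_q} = 0$ form an ideal containing all
$\Spec(\kappa')_+$. By Theorem \ref{thm:bachmann}(1) it contains $\tunit$.
\end{proof}

For a size $\lambda$, let $\mathcal{I}_\lambda \subset \D^G(k)$ be the ideal generated by the
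algebraic orbits of size less than $\lambda$. It is generated by compact dualisable objects, so the
associated localisation is smashing \cite[Section 3.3]{HPS97}. That is, there is a cofibre sequence
\begin{equation} \label{eq:separation}
  C_\lambda \to \tunit \to R_\lambda
\end{equation}
in $\D^G(k)$, where $C_\lambda \in \mathcal{I}_\lambda$, and $R_\lambda$ is a ring with
$R_\lambda \otimes \mathcal{I}_\lambda = 0$. The next result is where inverting $\rho$ is essential.

\begin{prop} \label{prop:concentrated}
If $O$ is an algebraic orbit of size $\lambda$, then $R_\lambda|_O$ is concentrated.
\end{prop}
\begin{proof}
Let $O'$ be an algebraic orbit of size less than $\lambda$. Then $DO'_+ \otimes R_\lambda = 0$, so
$[O'_+, R_\lambda] = 0$, and the ring $R_\lambda$ vanishes on $O'$. By Lemma \ref{lemm:rigid} it
vanishes on all orbits of size less than $\lambda$ over real closed extensions of $k$.

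Let $V$ be a moving bundle on $O$, and choose an affine bundle $Y \to V \setminus 0$ with $Y$ affine.
The stabiliser of a geometric point of $Y$ is a proper subgroup of the stabiliser of its image in
$O$. Thus all the orbits $Z_q$ have size less than $\lambda$, and $R_\lambda|_Y = 0$ by Lemma
\ref{lemm:detection}(2). By the projection formula,
$R_\lambda|_O \otimes (V \setminus 0)_+ \simeq R_\lambda|_O \otimes Y_+ = 0$.
\end{proof}

Given a base $S$ and an algebraic orbit $O$ over $k'$, we shall use the maps
\[ p\colon O \times_k S \xrightarrow{\pi} S' \xrightarrow{q} S, \qquad S' = S \times_k \Spec(k'). \]
Here $p$ is smooth and $q$ is finite \'etale. We use the same names for objects of $\D^G(k)$ and
their pullbacks to $S$ when no confusion can arise.

\begin{corr} \label{corr:generation}
For every base $S$, the category $\D^G(S)$ is generated as a localising subcategory by the objects
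$O_+ \otimes A$, where $O$ is an algebraic orbit and $A \in \D(S)$.
\end{corr}
\begin{proof}
Let $\mathcal{C}$ be the subcategory generated by these objects. We show by induction on
$\lambda = |O|$ that $p_\#\colon \D^G(O \times_k S) \to \D^G(S)$ takes values in $\mathcal{C}$. The
case $O = \Spec(k)$ is the corollary. By Proposition \ref{prop:phi}(1) there are two kinds of objects
to consider.

Any $B \in \D(S')$ is a retract of $q^* q_\# B$, since $q$ is finite \'etale. So $p_\# \pi^* B$ is a
retract of $p_\# p^* q_\# B \simeq O_+ \otimes q_\# B$, which lies in $\mathcal{C}$.

Let $E$ be the $\rho$-localisation of an object of $\mathcal{P}$. Then
$p_\# E \otimes R_\lambda \simeq p_\#(E \otimes p^* R_\lambda) = 0$ by Proposition
\ref{prop:concentrated}. Hence $p_\# E \simeq p_\# E \otimes C_\lambda$. This lies in the localising
subcategory generated by objects $O'_+ \otimes E' \simeq p'_\# p'^* E'$ with $|O'| < \lambda$, and
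these lie in $\mathcal{C}$ by induction.
\end{proof}

\section{Main Theorems}
\label{sec:main}

We first show that the base and the group contribute independently. Here $k$ is still any field of
characteristic zero.

\begin{thm} \label{thm:base-change}
Let $f\colon S \to \Spec(k)$ be a base, not necessarily affine. The functor
\[ \D^G(k) \otimes_{\D(k)} \D(S) \to \D^G(S), \qquad E \boxtimes A \mapsto f^*E \otimes A \]
is an equivalence.
\end{thm}
\begin{proof}
Both sides satisfy Zariski descent in $S$. (For the left hand side, write the limit defining descent
for $\D$ as a colimit along the $\D(k)$-linear functors $j_\#$.) So we may assume that $S$ is affine.
For $E \in \D^G(k)$ and $A \in \D(S)$ there is a canonical map
\[ \theta(E, A)\colon f^*(E^G) \otimes A \to (f^*E \otimes A)^G. \]
We claim that it is always an equivalence.

Call $E$ \emph{good} if $\theta(E \otimes E', A)$ is an equivalence for all $E'$ and $A$. The good
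objects form an ideal. We show by induction on $\lambda = |O|$ that $DO_+$ is good for every algebraic
orbit $O$. Taking $O = \Spec(k)$ then proves the claim.

By induction, $\mathcal{I}_\lambda$ consists of good objects. In view of \eqref{eq:separation}, it is
enough to treat $\theta(DO_+ \otimes E', A)$ when $E'$ is a multiple of $R_\lambda$. Then $E'$ and
$f^*E' \otimes A$ become concentrated after restriction to $O$, by Proposition
\ref{prop:concentrated}. Now if $N \in \D^G(S)$ is such that $p^*N$ is concentrated, and
$B \in \D(S)$, then Proposition \ref{prop:phi}(2) gives
\[ \map\bigl(B, (DO_+ \otimes N)^G\bigr) \simeq \map(p^*B, p^*N) \simeq \map(q^*B, \Phi^O N). \]
Thus $(DO_+ \otimes N)^G \simeq q_* \Phi^O N$, and likewise over $k$. These identifications are
obtained by applying the symmetric monoidal functor $\Phi^O$, which commutes with $f^*$. They therefore
turn $\theta(DO_+ \otimes E', A)$ into the canonical map
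\[ f^* q_* \Phi^O E' \otimes A \to q_*(f^* \Phi^O E' \otimes q^*A). \]
This is an equivalence because $q$ is finite \'etale, so that $q_* \simeq q_\#$. The claim follows.

The category $\D(k)$ is generated by dualisable objects, so $(-)^G\colon \D^G(k) \to \D(k)$ is
$\D(k)$-linear. Consequently the functor $A \mapsto \tunit \boxtimes A$ has the cocontinuous right
adjoint $E \boxtimes A \mapsto f^*(E^G) \otimes A$. Let $E_1$ be dualisable and $A_1$ compact. Then
$E_1 \boxtimes A_1$ and its image in $\D^G(S)$ are compact, and our functor induces on
$\map(E_1 \boxtimes A_1, E_2 \boxtimes A_2)$ the map $\map(A_1, \theta(DE_1 \otimes E_2, A_2))$. By
Lemma \ref{lemm:dualisable} the objects $E_1 \boxtimes A_1$ generate, so the functor is fully faithful.
It is essentially surjective by Corollary \ref{corr:generation}.
\end{proof}

Now let $k = \RR$. For $Y \in \Sm^G_\RR$, the space $Y(\CC)$ is a smooth $\Gamma$-manifold. We check
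that $Y \mapsto \Sigma^\infty Y(\CC)_+ \in \Sp^\Gamma$ satisfies the conditions of (E1). Let
$H \subset \Gamma$ be closed. On $H$-fixed points, a Nisnevich square gives a square of manifolds
consisting of an open inclusion and a local homeomorphism which is bijective over the complement. Such a
square is a homotopy pushout \cite{DI04}. An affine bundle gives a bundle of affine spaces on $H$-fixed
points. Finally $\Th(V)$ is sent to the representation sphere $S^{V(\CC)}$. We obtain a cocontinuous
symmetric monoidal functor
\[ r\colon \SH^G(\RR) \to \Sp^\Gamma. \]
It takes $\Gm$ to the unit circle $S^\sigma \subset \CC^\times$, and $\rho$ to $a$.

An equivariant map $O_H \to Y$ is the same as a point of $Y(\CC)^{\mathcal{H}} = Y(\CC)^H$. Write
$\Phi^H\colon \Sp^\Gamma \to \Sp$ for the usual geometric fixed points, and $r_\RR$, $r_\CC$ for
non-equivariant real and complex realisation. By (E1) we find
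\begin{equation} \label{eq:phi-compatible}
  \Phi^H r \simeq r_\RR \Phi^{O_H} \quad \text{if } H \not\subset K, \qquad
  \Phi^H r \simeq r_\CC \Phi^{O_H} \quad \text{if } H \subset K.
\end{equation}

\begin{prop} \label{prop:real}
The induced functor $r\colon \D^G(\RR) \to \Sp^\Gamma[a^{-1}]$ is an equivalence.
\end{prop}
\begin{proof}
The target consists of the $\Gamma$-spectra with trivial restriction to $K$. It is compactly generated by
the images of the $\Gamma/H_+$ with $H \not\subset K$. By Theorem \ref{thm:bachmann} we have
$\D(\RR) \simeq \Sp$ and $\D(\CC) = 0$. So by Corollary \ref{corr:generation} and Lemma
\ref{lemm:compact}, the source is compactly generated by the $O_{H+}$ with $H \not\subset K$, and
$r(O_{H+}) \simeq \Gamma/H_+$. It remains to show that for $O = O_H$ with $H \not\subset K$, the map
\begin{equation} \label{eq:ff}
  \map(O_+, E) \to \map(rO_+, rE) \simeq (rE)^H
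\end{equation}
is an equivalence for all $E \in \D^G(\RR)$. We use induction on $\lambda = |O|$. Both sides are
cocontinuous in $E$. By \eqref{eq:separation} there are two cases.

Suppose that $E = DO'_+ \otimes E'$ with $|O'| < \lambda$. Then
$\map(O_+, E) \simeq \map(O'_+, DO_+ \otimes E')$. This identification is compatible with $r$, which is
symmetric monoidal. So \eqref{eq:ff} is an equivalence by induction. (If $O'$ is an orbit over $\CC$, then
$E = 0$.) Such objects generate $\mathcal{I}_\lambda$.

Suppose that $E$ is a multiple of $R_\lambda$. Let $H' \subsetneq H$ be closed. If $H' \not\subset K$, then
$H' \cap K \subsetneq H \cap K$, so $|O_{H'}| < \lambda$ and $rE \otimes \Gamma/H'_+ = 0$. If
$H' \subset K$, the same holds because $a$ is invertible on $rE$. Thus $rE$ is trivial on all proper
subgroups of $H$, and the canonical map $(rE)^H \to \Phi^H rE$ is an equivalence. Consider the diagram
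\begin{equation*}
\begin{CD}
\map(O_+, E)           @>>> (rE)^H \\
@VVV                        @VVV   \\
\map(\tunit, \Phi^O E) @>{r_\RR}>> \Phi^H rE.
\end{CD}
\end{equation*}
Each vertical map applies geometric fixed points and then restricts to the point given by the identity of
the orbit. So the diagram commutes by \eqref{eq:phi-compatible}. The left hand map is an equivalence by
Propositions \ref{prop:concentrated} and \ref{prop:phi}(2), and the bottom map by Theorem
\ref{thm:bachmann}(2). Hence so is the top map.
\end{proof}

Putting the two results together, we obtain our main theorem.

\begin{thm} \label{thm:main}
Let $k \subset \RR$ be a subfield with only one ordering, $G$ a reductive group over $k$, and $S$ a
Noetherian $k$-scheme of finite dimension. There is a symmetric monoidal equivalence
\[ \SH^G(S)[\rho^{-1}] \simeq \Sp(RS) \otimes \Sp^\Gamma[a^{-1}], \]
natural in $S$.
\end{thm}
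\begin{proof}
We have $\D(k) \simeq \Sp \simeq \D(\RR)$ by Theorem \ref{thm:bachmann}. Theorem \ref{thm:base-change} for
the base $\Spec(\RR)$ thus gives $\D^G(k) \simeq \D^G(\RR)$, which is $\Sp^\Gamma[a^{-1}]$ by Proposition
\ref{prop:real}. Now apply Theorems \ref{thm:base-change} and \ref{thm:bachmann} to $S$.
\end{proof}

For a closed subgroup $H \subset \Gamma$, let $W_H = N_\Gamma(H)/H$, and let $BW_H^{ad}$ be the Thom spectrum
of the adjoint representation over $BW_H$. Write $C(-,-)$ for locally constant functions.

\begin{corr} \label{corr:stems}
Let $k$ and $G$ be as in Theorem \ref{thm:main}, and let $F/k$ be a field extension, with space of orderings
$RF$. Then
\[ \colim_n\, [\Sigma^i \tunit, \Gmp{n}]_{\SH^G(F)} \cong
   C\Bigl(RF, \bigoplus_{(H)} \pi_i BW_H^{ad}\Bigr). \]
The colimit is along $\rho$, and the sum is over conjugacy classes of closed subgroups $H \subset \Gamma$ not
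contained in $K$.
\end{corr}
\begin{proof}
The units of both factors in Theorem \ref{thm:main} are compact. So the endomorphism spectrum of the unit of
$\D^G(F)$ is the tensor product of the two endomorphism spectra. Since $RF$ is profinite, the first is the
filtered colimit of the duals of its finite quotients. The second is
$(\Sigma^\infty S^{\infty\sigma})^\Gamma$. The space $(S^{\infty\sigma})^H$ is contractible for $H \subset K$
and is $S^0$ otherwise. So the tom Dieck splitting \cite[Section V.11]{LMS86} identifies the second spectrum
with $\bigoplus_{(H)} BW_H^{ad}$.
\end{proof}

\paragraph{Example.} For $G = \Gm$ we have $\Gamma = O(2)$. The relevant subgroups are $O(2)$ and the dihedral
groups, and the latter have Weyl groups of order two. This gives the formula of the introduction. For the
anisotropic form $G = SO(2)$ we have $\Gamma = SO(2) \times \ZZ/2$. Now every finite subgroup not contained in
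$K$ contributes a copy of $\Sigma \CC P^\infty_+$. So the rational $\rho$-local stems over $\RR$ are
concentrated in degree zero for $\Gm$, whereas for $SO(2)$ they have infinite dimension in every positive odd
degree.

\paragraph{Remark.} After inverting $2$, the $\rho$-localisation agrees with the $\eta$-localisation and is a
direct factor \cite[Lemma 39]{Bac18}. Theorem \ref{thm:main} therefore also describes the minus part of
$\SH^G(S)[1/2]$.

\section{Application 1: The Reduced Motivic Burnside Ring}

From now on we no longer invert $\rho$. Let $x \in [\tunit, \tunit]_{\SH^G(k)}$. For an orbit $O$ over $F$,
Morel's theorem \cite{Mor04} lets us view $\Phi^O(x)$ as an element of $GW(F)$.

\begin{prop} \label{prop:nilpotent}
The element $x$ is nilpotent if and only if, for every algebraic orbit $O$, the rank and all signatures of
$\Phi^O(x)$ vanish.
\end{prop}
\begin{proof}
The condition is necessary, because ranks and signatures are ring homomorphisms to $\ZZ$. Assume that it holds,
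and let $O$ be an orbit over any extension $F/k$. The rank of $\Phi^O(x)$ can be computed over an algebraic
closure of $F$, and each signature over a real closure. There $O$ comes from an algebraic orbit, by Lemma
\ref{lemm:rigid}. So all these numbers vanish. By Pfister's description of the nilradical of the Witt ring
\cite[Section III.3]{MH73}, the element $\Phi^O(x)$ is nilpotent.

Consider the ring $R = \tunit[x^{-1}]$. We have just seen that $\Phi^O R = 0$ for all orbits over all extensions
of $k$. We show by induction on $|O|$ that $R|_O = 0$ for all these orbits. Let $V$ be a moving bundle on $O$,
and $Y \to V \setminus 0$ an affine bundle with $Y$ affine. The orbits $Z_q$ of $Y$ are smaller than $O$, so
$R|_Y = 0$ by induction and Lemma \ref{lemm:detection}(1). Hence $R|_O$ is concentrated, and it vanishes by
Proposition \ref{prop:phi}(2).

For $O = \Spec(k)$ we obtain $R = 0$. As $\tunit$ is compact, $x$ is nilpotent.
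\end{proof}

We need two theorems of tom Dieck about a compact Lie group $\Gamma$; see \cite[Section 5]{tD79} or
\cite[Section V.2]{LMS86}. The ring $A(\Gamma)$ is additively generated by the Euler characteristics
$\chi(\Gamma/H_+)$. Moreover an element $y \in A(\Gamma)$ is determined by the degrees of the maps $\Phi^H(y)$,
so that $A(\Gamma)$ is reduced.

\begin{thm} \label{thm:burnside}
For a reductive group $G$ over $\RR$, the ring homomorphism
\[ r\colon [\tunit, \tunit]_{\SH^G(\RR)} \to A(\Gamma) \]
is surjective, and its kernel is the nilradical. For a reductive group $G$ over $\CC$ with maximal compact
subgroup $K$, the same holds for $[\tunit, \tunit]_{\SH^G(\CC)} \to A(K)$.
\end{thm}
\begin{proof}
The object $O_{H+}$ is dualisable by Lemma \ref{lemm:dualisable}. By Lemma \ref{lemm:compact}, $r$ takes its
Euler characteristic to $\chi(\Gamma/H_+)$. So $r$ is surjective.

By \eqref{eq:phi-compatible}, the degree of $\Phi^H(rx)$ is the signature of $\Phi^{O_H}(x)$ if
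$H \not\subset K$, and its rank if $H \subset K$. The rank at an orbit over $\RR$ equals the rank at its
complexification. Every algebraic orbit is some $O_H$, so $rx = 0$ if and only if $x$ satisfies the criterion of
Proposition \ref{prop:nilpotent}.

Over $\CC$ the realisation $\SH^G(\CC) \to \Sp^K$ is constructed in the same way. The algebraic orbits are the
$G/H_\CC$ with $H \subset K$ closed, and they realise to $K/H$. The argument is then the same, with only ranks to
consider.
\end{proof}

\begin{corr}
Let $k = \RR$ or $\CC$. The motivic Burnside ring of $G$ has no idempotents other than $0$ and $1$ if and only if
$G$ is solvable.
\end{corr}
\begin{proof}
Idempotents lift uniquely modulo the nilradical. The Burnside ring of a compact Lie group has only trivial
idempotents if and only if the group is solvable \cite[Section 5.11]{tD79}. Finally $K$ is Zariski dense in
$G(\CC)$, and has index two in $\Gamma$ when $k = \RR$.
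\end{proof}

\section{Application 2: Split Tori}

We do not determine the nilradical for general $G$. For split tori, however, isotropy separation leads to a
complete answer. We follow the outline of the proof of the tom Dieck splitting \cite{LMS86, GH23}, with a
calculation on projective spaces in place of the Adams isomorphism. We use Morel's theorems
\cite{Mor04, Mor05} that in $\SH(k)$ we have $[\tunit, \Gmp{j}] = K^{MW}_j(k)$, and
$[\tunit, \Sigma^i \Gmp{j} \otimes Y_+] = 0$ for $i > 0$ and $Y$ smooth.

Let $T$ be a split torus over $k$ with character lattice $M$. For a subgroup $L \subset M$, let $T_L$ be the
quotient torus with character lattice $L$, and $H_L$ the kernel of $T \to T_L$. For $\chi \in M$, write $V_\chi$
for the corresponding representation of dimension one. Choose a basis $\chi_1, \dots, \chi_d$ of $L$. For
$n = (n_1, \dots, n_d) \in \mathbb{N}^d$ put
\[ U_n = \prod_{i=1}^d (V_{\chi_i}^{n_i + 1} \setminus 0), \qquad ET_L = \colim_n U_n. \]
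The motivic $T_L$-space $ET_L$ has two properties that we need. Firstly $ET_L \times T_L \to T_L$ is an
equivalence, because $\mathbb{A}^\infty \setminus 0$ is contractible. Secondly each $U_n$ is covered by finitely
many invariant open subsets which map equivariantly to $T_L$.

\begin{lemm} \label{lemm:free-part}
For all $j \in \ZZ$ we have
$[\tunit, \Gmp{j} \otimes ET_{L+}]_{\SH^{T_L}(k)} \cong K^{MW}_{d+j}(k)$, where $d = \rk L$.
\end{lemm}
\begin{proof}
For any representation $V$, the object $(V \setminus 0)_+$ is the fibre of $\tunit \to \Th(V)$. Dualising, we get
$(V \setminus 0)_+ \simeq \Sigma^{-1} \Th(V) \otimes D(V \setminus 0)_+$. Hence
\[ U_{n+} \simeq \Sigma^{-d}\, \Th\Bigl(\bigoplus_i V_{\chi_i}^{n_i+1}\Bigr) \otimes DU_{n+}. \]
The scheme $U_n$ is a Zariski locally trivial $T_L$-torsor over $P_n = \prod_i \PP^{n_i}$. So
$\SH^{T_L}(U_n) \simeq \SH(P_n)$, and $V_{\chi_i}$ corresponds to the bundle $\mathcal{O}(1)$ of the $i$-th
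factor. By the Euler sequences, the Thom space above corresponds to $\Th(T_{P_n} \oplus \mathcal{O}^d)$. Writing
$g\colon P_n \to \Spec(k)$, we find from (E4) that
\[ (U_{n+})^{T_L} \simeq \Sigma^{-d} g_* \Th(T_{P_n} \oplus \mathcal{O}^d) \simeq \Gmp{d} \otimes P_{n+}. \]
The spectrum $P_{n+}$ is the sum of $\tunit$ and an iterated extension of spheres $\Sigma^m \Gmp{m}$ with
$m \ge 1$. So $[\tunit, \Gmp{j} \otimes U_{n+}] \cong K^{MW}_{d+j}(k)$ for every $n$.

It remains to see that the system is eventually constant. Suppose that $n'$ is obtained from $n$ by raising $n_i$
by one. By purity, the cofibre of $U_{n+} \to U_{n'+}$ is $\Th(V_{\chi_i}^{n_i+1}) \otimes U_{m+}$, where $m$ is
obtained from $n$ by replacing $n_i$ with $0$. The bundle $V_{\chi_i}$ is trivial on $U_m$. So the fixed points of
the cofibre are $\Sigma^{n_i+1} \Gmp{(n_i+1+d)} \otimes P_{m+}$. For $n_i \ge 1$, the transition map therefore
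induces an isomorphism on $[\tunit, \Gmp{j} \otimes -]$.
\end{proof}

The functor $Y \mapsto Y^{H_L}$ from smooth $T$-schemes to smooth $T_L$-schemes preserves products, Nisnevich
squares, vector bundles and affine bundles. It thus extends to cocontinuous symmetric monoidal functors on pointed
motivic spaces and on spectra. We denote the latter by $\Phi^L\colon \SH^T(k) \to \SH^{T_L}(k)$.

\begin{lemm} \label{lemm:phi-normal}
Let $E \in \SH^T(k)$ satisfy $E \otimes (V_\chi \setminus 0)_+ = 0$ for all $\chi \notin L$. Then the map
$E^T \to (\Phi^L E)^{T_L}$ induced by $\Phi^L$ is an equivalence.
\end{lemm}
\begin{proof}
Let $\mathcal{P}$ be the ideal generated by the $(V_\chi \setminus 0)_+$ with $\chi \notin L$. If $V^{H_L} = 0$,
then $\tunit \to \Th(V)$ is a tensor product of maps $\tunit \to \Th(V_\chi)$ with $\chi \notin L$, so
$(V \setminus 0)_+ \in \mathcal{P}$. An affine $T$-scheme without $H_L$-fixed points maps to such a
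$V \setminus 0$. We can now repeat the proof of Proposition \ref{prop:phi}, with $Y^{H_L}$ in place of $Y^{fix}$
and inflation along $T \to T_L$ in place of $\pi^*$. It shows that $\Phi^L$ induces an equivalence
$\SH^T(k)/\mathcal{P} \simeq \SH^{T_L}(k)$, and that $E$ is right orthogonal to $\mathcal{P}$.
\end{proof}

Let $X$ be a pointed motivic $T$-space. We suppress $\Sigma^\infty$, but write $X^{H_L}$ only for fixed points of
spaces. The projection $ET_L \to \ast$, inflation, and the map $X^{H_L} \to X$ give a composite
\[ s_L\colon (ET_{L+} \wedge X^{H_L})^{T_L} \to (X^{H_L})^{T_L} \to (\Sigma^\infty X)^T \]
in $\SH(k)$, where the outer fixed points are those of suspension spectra.

\begin{prop} \label{prop:splitting}
For every $X$, the map
\[ s = \sum_L s_L\colon \bigoplus_{L \subset M} (ET_{L+} \wedge X^{H_L})^{T_L} \to (\Sigma^\infty X)^T \]
is an equivalence.
\end{prop}
\begin{proof}
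Both sides are cocontinuous in $X$. We show that for each $L$, the map $s$ is an equivalence on all spaces
$X \wedge T_{L+}$. The case $L = 0$ is the proposition. Since $M$ is Noetherian, we may assume the statement for all
$L' \supsetneq L$.

Let $C$ be the colimit of the \v{C}ech nerve of $\coprod_{\chi \notin L} (V_\chi \setminus 0)$, and let $\tilde C$ be
the cofibre of $C_+ \to S^0$. For $\chi \notin L$ put $L' = L + \ZZ\chi$. The surjection $L \oplus \ZZ\chi \to L'$
splits, so there is an equivariant map $T_L \times (V_\chi \setminus 0) \to T_{L'}$. Thus
$X \wedge T_{L+} \wedge C_+$ is built under colimits from retracts of spaces $X'' \wedge T_{L'+}$ with
$L' \supsetneq L$, and $s$ is an equivalence on it.

It remains to treat $X' = X \wedge T_{L+} \wedge \tilde C$. We claim that only the summand indexed by $L$ is non-zero.
Consider the summand indexed by $L'$. If $L \not\subset L'$, then $(T_L)^{H_{L'}}$ is empty. If $L \subsetneq L'$,
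choose $\chi \in L' \setminus L$. Then $\tilde C^{H_{L'}}$ becomes contractible after smashing with $Y_+$, for any
smooth $T_{L'}$-scheme $Y$ which maps to $V_\chi \setminus 0$. In particular this holds if $Y$ maps to $T_{L'}$. By
Zariski descent, $ET_{L'+} \wedge \tilde C^{H_{L'}}$ is contractible. This proves the claim.

We have $X'^{H_L} = X^{H_L} \wedge T_{L+}$, so the first map in $s_L$ is an equivalence. The second is a section of the
map $(\Sigma^\infty X')^T \to (X'^{H_L})^{T_L}$ induced by $\Phi^L$. This is an equivalence by Lemma
\ref{lemm:phi-normal}, because $\tilde C \wedge (V_\chi \setminus 0)_+$ is contractible for $\chi \notin L$.
\end{proof}

\begin{thm} \label{thm:torus}
Let $T$ be a split torus over a field $k$ of characteristic zero, with character lattice $M$. For every $j \in \ZZ$
there is an isomorphism of abelian groups
\[ [\tunit, \Gmp{j}]_{\SH^T(k)} \cong \bigoplus_{L \subset M} K^{MW}_{j + \rk L}(k). \]
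\end{thm}
\begin{proof}
Take $X = S^0$ in Proposition \ref{prop:splitting} and apply $[\tunit, \Gmp{j} \otimes -]$. This commutes with sums,
and the summands are computed in Lemma \ref{lemm:free-part}.
\end{proof}

\paragraph{Example.} Let $k = \CC$. The Burnside ring of a compact torus is $\ZZ$, and for $d \ge 1$ the group
$K^{MW}_d(\CC) = K^M_d(\CC)$ is divisible. So by Theorem \ref{thm:burnside}, the nilradical of the motivic Burnside
ring of $T$ is $\bigoplus_{L \ne 0} K^M_{\rk L}(\CC)$. For $T = \Gm$ the ring is additively
$\ZZ \oplus \bigoplus_{n \ge 1} \CC^\times$.

\end{document}
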